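\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[The infinity-heat equation in the plane]{The infinity-heat equation in the plane:\\ Optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Planar $\infty$-harmonic functions are now known to have a $1/3$-H\"older gradient. We prove the parabolic version of this theorem. Viscosity solutions of the normalized $\infty$-heat equation in two space dimensions satisfy an interior $C^{1,1/3}$ estimate, and the exponent is optimal. For the family $u_t=|\nabla u|^{h-3}\Delta_\infty u$, $h\geq1$, the optimal exponent is $\min\{1/3,1/h\}$. It is attained for every $h\neq3$, and up to a logarithm for $h=3$. Where the gradient does not vanish, the exponent $1/3$ is attained for every $h$.

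Near critical points the proof follows an injectivity property of the gradient from one scale to the next. Elsewhere it rests on a maximum principle for four points on a line, in which the time derivatives cancel.
\end{abstract}

\maketitle

\section{Introduction}

Let $h\geq1$. We study functions $u(z,t)$, $z=(x,y)\in\mR^2$, that satisfy
\begin{equation}\label{eq:pde}
u_t=|\nabla u|^{h-3}\Delta_\infty u,\qquad \Delta_\infty u=u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}.
\end{equation}
The case $h=1$ is the normalized $\infty$-heat equation \cite{JK}, and $h=3$ is the equation $u_t=\Delta_\infty u$ of \cite{CW}. See \cite{PV} for the intermediate cases.

Solutions are understood in the viscosity sense. Thus $u$ is continuous, and whenever $\varphi\in C^2$ touches $u$ or $-u$ from above, there is a unit vector $\nu$ such that
\[ \nabla\varphi=|\nabla\varphi|\nu\qquad\text{and}\qquad \varphi_t\leq|\nabla\varphi|^{h-1}\,\nu^\top D^2\varphi\,\nu \]
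at the touching point. Here $0^0=1$, and $\nabla$, $D^2$ act in space. Write $Q_r=B_r\times(-r^2,r^2)$, $Z=(z,t)$ and $d(Z,Z')=|z-z'|+|t-t'|^{1/2}$. Put
\[ \omega(r)=\begin{cases} r^{1/3} & \text{if } 1\leq h<3,\\ r^{1/3}(1+|\log r|)^7 & \text{if } h=3,\\ r^{1/h} & \text{if } h>3.\end{cases} \]

\begin{theorem}\label{thm}
Let $u$ be a bounded solution of \eqref{eq:pde} in $Q_1\subset\mR^2\times\mR$. Then $\nabla u$ exists and is continuous, and the following hold.
\begin{enumerate}
\item[(i)] There is a constant $C$, depending only on $h$ and $\sup|u|$, such that
\[ |\nabla u(Z)-\nabla u(Z')|\leq C\,\omega\big(d(Z,Z')\big),\qquad Z,Z'\in Q_{1/2}. \]
\item[(ii)] For every $h\geq1$, locally in the open set $\{\nabla u\neq0\}$,
\[ |\nabla u(Z)-\nabla u(Z')|\leq C\,d(Z,Z')^{1/3}. \]
\end{enumerate}
\end{theorem}

The examples in Section~\ref{sec:examples} show that none of the spatial exponents can be increased. For $h=1$ the equation is homogeneous, and (i) becomes
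\[ |\nabla u(Z)-\nabla u(Z')|\leq C\,\sup|u|\;d(Z,Z')^{1/3} \]
with an absolute constant.

The time-independent solutions are the $\infty$-harmonic functions. In the plane they are $C^1$ by Savin \cite{Savin} and $C^{1,\alpha}$ by Evans and Savin \cite{ES}. Brustad \cite{Brustad} reached the exponent $1/3$ when the gradient is non-zero and has a Lipschitz inverse, and Xu \cite{Xu} proved it in general. Sobral, Teixeira and Urbano \cite{STU} derived uniform estimates below the endpoint from Xu's work. The Theorem contains these regularity results, and its proof does not use them.

For the parabolic $p$-Laplace equations with $p<\infty$, H\"older gradient estimates are found in \cite{JS,IJS} and time derivative estimates in \cite{LLYZ,LY}. For the normalized $\infty$-heat equation, \cite[Remark~1.4]{LY} records Lipschitz continuity in space \cite{JK} and $1/2$-H\"older continuity in time.

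\begin{remark}
One cannot simply regard $u_t$ as a bounded right-hand side in an elliptic equation. The inequality $|\Delta_\infty u|\leq1$ is invariant under $u\mapsto r^{-4/3}u(r\,\cdot)$, so near a non-critical point the resulting error has the same size at every scale. Proposition~\ref{prop:four} avoids this by comparing four points at which the time derivatives add up to almost zero. The closest earlier argument we know is the three-point flatness estimate in \cite{OpenAI}. It is the fourth point that produces the exponent $1/3$.
\end{remark}

\begin{remark}
Two questions are left open. We do not know whether the logarithm is needed at critical points when $h=3$. We also prove nothing about the optimal exponent in three or more space dimensions, where even for stationary solutions only a non-explicit exponent is available \cite{OpenAI}. Both main steps below are planar.
\end{remark}

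\section{Proof of Theorem}

Throughout, $u$ is a bounded solution in $Q_1$. Constants $C$ may depend on $h$ and on a bound for $|u|$. The equation is invariant under rigid motions, under $u\mapsto-u$, and under
\begin{equation}\label{eq:scaling}
u(z,t)\mapsto A^{-1}u\big(rz,\,r^{h+1}A^{1-h}t\big),\qquad r,A>0.
\end{equation}
The equation is mostly used in the following form.

\begin{lemma}\label{lem:sums}
Let $u_1,\dots,u_N\in\{u,-u\}$. Suppose that $\sum_i u_i(Z_i)-\Psi(Z_1,\dots,Z_N)$ has a local maximum at a point near which $\Psi$ is $C^2$. Then there are unit vectors $\nu_i$ with $\nabla_i\Psi=|\nabla_i\Psi|\nu_i$ such that, with $A_i:=|\nabla_i\Psi|^{(h-1)/2}\nu_i$,
\[ \sum_i\lambda_i^2\,\partial_{t_i}\Psi\leq\ddot\Psi\qquad\text{for all }\lambda_1,\dots,\lambda_N\in\mR. \]
The dots denote derivatives along the straight motion $\dot z_i=\lambda_iA_i$, $\dot t_i=0$.
\end{lemma}

\begin{proof}
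Let $\mathcal A$ be the Hessian of $\Psi$ in all variables. For $\epsilon>0$, the theorem of sums \cite[Theorem~3.2]{CIL} gives $3\times3$ matrices $X_i$ with $\operatorname{diag}(X_i)\leq\mathcal A+\epsilon\mathcal A^2$, such that $(D_{Z_i}\Psi,X_i)$ lies in the closed superjet of $u_i$. The definition of a solution passes to closed superjets, so $\partial_{t_i}\Psi\leq(A_i,0)^\top X_i(A_i,0)$ for suitable $\nu_i$. Multiply by $\lambda_i^2$, add, and let $\epsilon\to0$ along a sequence for which the $\nu_i$ converge.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $\theta=1$ if $h>1$, and let $\theta<1$ be arbitrary if $h=1$. Then
\[ |u(z,t)-u(z',s)|\leq C_\theta\big(|z-z'|+|t-s|^\theta\big)\qquad\text{in }Q_{3/4}. \]
Also, a $p$-harmonic function $v$ in $B_1$ with $|v|\leq1$ has $|\nabla v|\leq C$ in $B_{7/8}$, with $C$ independent of $p>2$.
\end{lemma}

The proof is given in the appendix. We record two consequences.

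First, let $\delta>0$, or $\delta=0$ if $h>1$. For $0<r<1$ we have
\begin{equation}\label{eq:time}
|u(z,t)-u(z,s)|\leq M|t-s|+r^3,\qquad M=C_\delta r^{-\delta}\geq1.
\end{equation}
Hence, if $t$ maximizes $\pm u(z,t)-M^2r^{-3}(t-s)^2$, then
\begin{equation}\label{eq:penalty}
M|t-s|\leq2r^3\qquad\text{and}\qquad \big|\partial_t\big(M^2r^{-3}(t-s)^2\big)\big|\leq4M,
\end{equation}
and the maximum exceeds $\pm u(z,s)$ by at most $2r^3$.

Second, compare difference quotients with step $\ell=|t-s|^{1/2}$ at the times $t$ and $s$, and use the lemma with $\theta\geq2/3$. This shows that a spatial modulus of continuity for $\nabla u$ that dominates $\ell^{1/3}$ also holds with respect to $d$. So it is enough to prove spatial estimates.

\medskip

We begin with stationary solutions. Identify $\mR^2$ with $\mC$, and for $c\in\mC$ put
\[ w_c(P):=\tfrac14|P|^2\Real(\bar cP^2),\qquad f_c:=\nabla w_c. \]
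The function $w_1=\frac14(P_1^4-P_2^4)$ is the potential of the inverse gradient of Aronsson's solution, computed in \cite[Section~3.2]{Brustad}. We have $f_1(P)=(P_1^3,-P_2^3)$, and $f_c(P)=|c|e^{i\psi}f_1(e^{-i\psi}P)$ for $c=|c|e^{2i\psi}$. Therefore
\begin{equation}\label{eq:fc}
\tfrac18|c|\,|P-P'|^3\leq|f_c(P)-f_c(P')|\leq3|c|\max\{|P|,|P'|\}^2|P-P'|.
\end{equation}
In particular, for $P\neq P'$ the real-linear map $c\mapsto f_c(P)-f_c(P')$ is invertible.

\begin{definition}
For $v\in C^1$ let $F_c(z):=z-f_c(\nabla v(z))$. We say that $v$ is \emph{$\mu$-injective} in a set if $F_c$ is injective there for all $|c|<\mu$.
\end{definition}

Suppose that $v$ is $\mu$-injective and $\nabla v(z)\neq\nabla v(z')$. The solution $c$ of $F_c(z)=F_c(z')$ then has $|c|\geq\mu$, and \eqref{eq:fc} gives
\begin{equation}\label{eq:injholder}
|\nabla v(z)-\nabla v(z')|\leq2\big(|z-z'|/\mu\big)^{1/3}.
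\end{equation}
The first key result is that $\mu$-injectivity passes from the boundary to the interior with no loss in $\mu$. The argument is of Rad\'o--Kneser type, applied to the hodograph solutions of the $p$-Laplace equation \cite{IM}.

\begin{proposition}\label{prop:inj}
Let $D'\Subset D$ be discs, and let $v$ be $\infty$-harmonic in a neighbourhood of $\overline D$. Then $v\in C^1(\overline D)$. If
\begin{equation}\label{eq:bdry}
F_c(z)\neq F_c(z')\qquad\text{for all }z\in\partial D,\ z'\in\overline{D'},\ |c|\leq\mu,
\end{equation}
then $v$ is $\mu$-injective in $D'$.
\end{proposition}

\begin{proof}
For $p>2$ let $k\in(2,4)$ solve $k(k-1)=(p-1)(4-k)$. Put
\[ w^p_c(P):=\tfrac14|P|^{k-2}\Real(\bar cP^2),\qquad f^p_c:=\nabla w_c^p. \]
As $p\to\infty$ we have $k\to4$, and $f_c^p\to f_c$ locally uniformly in $(c,P)$.

\emph{Step 1.} Let $v_p$ be non-constant and $p$-harmonic near $\overline D$. It is $C^1$, it has finitely many critical points in $\overline D$, and it is smooth elsewhere \cite{BI,Manfredi}. Suppose that $F^p_c(z):=z-f^p_c(\nabla v_p(z))$ satisfies \eqref{eq:bdry}. We claim that $F:=F_c^p$ is injective on the non-critical points of $D'$ for $|c|\leq\mu$. We may assume $c\neq0$.

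At a non-critical point let $H=D^2v_p$ and $W=D^2w^p_c(\nabla v_p)$. In an orthonormal frame whose first vector is parallel to $\nabla v_p$,
\[ (p-1)H_{11}+H_{22}=0,\qquad W_{11}+(p-1)W_{22}=0,\qquad W\neq0. \]
Thus $\det W<0$, and $N:=W^{-1}-H$ satisfies $(p-1)N_{11}+N_{22}=0$. It follows that $|W|^2\leq-C_p\det W$ and $|N|^2\leq-C_p\det N$. Since $DF=WN$, we get $|DF|^2\leq C_p^2\det DF$.

So $F$ is quasiregular off the critical points, and it is not constant by \eqref{eq:bdry}. Hence it is open and discrete there, with positive local indices \cite{AIM}. Shrinking $c$ to $0$ and using \eqref{eq:bdry} shows that $\deg(F,D,F(z'))=1$ for every $z'\in D'$.

Suppose that two non-critical points of $D'$ have the same image. By openness, all nearby values have two preimages in $D'$. One of these values is not the image of a critical point, and its degree is at least $2$. This contradiction proves the claim.

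\emph{Step 2.} We may assume that $v$ is not constant on $\overline D$. Let $v_p$ be $p$-harmonic in a slightly larger disc, with the boundary values of $v$. Then $v_p\to v$ uniformly \cite{BDM,Jensen}, and by Lemma~\ref{lem:basic} the gradients are locally bounded, uniformly in $p$.

We show that the gradients converge locally uniformly, a fact first proved in \cite{Xu}. If not, then along a subsequence there are non-critical points $z_p,z_p'$ with a common interior limit, at which $\nabla v_p$ tends to two different vectors. For large $p$ we can solve $F_c^p(z_p)=F^p_c(z_p')$ for $c=c_p$, and $c_p\to0$. But the gradient bound gives \eqref{eq:bdry} for $F^p_c$, on two fixed discs around the limit point and with a fixed small $\mu$. This contradicts Step 1.

\emph{Step 3.} By Step 2, the hypothesis \eqref{eq:bdry} for $v$ implies the same for $F^p_c$ when $p$ is large. Suppose $F_{c_0}(z)=F_{c_0}(z')$ with $z\neq z'$ in $D'$ and $|c_0|<\mu$. Then $\nabla v(z)\neq\nabla v(z')$. Choose non-critical points $z_p\to z$ and $z'_p\to z'$ of $v_p$, and solve $F_c^p(z_p)=F^p_c(z_p')$ for $c=c_p$. Then $c_p\to c_0$, which again contradicts Step 1.
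\end{proof}

\begin{corollary}\label{cor:stat}
Let $v$ be $\infty$-harmonic in $B_r$ with $\osc v\leq A$. Then $v$ is $(c_0r^4/A^3)$-injective in $B_{3r/4}$, where $c_0>0$ is absolute. In that disc $|\nabla v|\leq CA/r$ and $[\nabla v]_{1/3}\leq CAr^{-4/3}$. If $\tilde v$ is another such function and $|v-\tilde v|\leq\epsilon A$, then $|\nabla v-\nabla\tilde v|\leq C\epsilon^{1/4}A/r$ in $\overline B_{2r/3}$.
\end{corollary}

\begin{proof}
Comparison with cones gives $|\nabla v|\leq8A/r$ in $B_{7r/8}$. Since $|f_c(P)|\leq|c||P|^3$, condition \eqref{eq:bdry} holds with $D=B_{7r/8}$ and $D'=B_{3r/4}$. The rest follows from \eqref{eq:injholder} and interpolation.
\end{proof}

Next we compare a time slice of $u$ with a stationary solution.

\begin{lemma}\label{lem:replace}
Let $(z_0,t_0)\in Q_{2/3}$, let $r$ be small, and let $M$ be as in \eqref{eq:time}. Suppose that $\osc_{B_r(z_0)}u(\cdot,t_0)\leq A$. Let $v$ be $\infty$-harmonic in $B_r(z_0)$ with the boundary values of $u(\cdot,t_0)$. Then
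\[ |u(\cdot,t_0)-v|\leq CAK^{1/(h+2)}+2r^3,\qquad K:=Mr^{h+1}A^{-h}. \]
\end{lemma}

\begin{proof}
Put $\bar u(z):=\max_t\big(u(z,t)-M^2r^{-3}(t-t_0)^2\big)$. By \eqref{eq:penalty}, $0\leq\bar u-u(\cdot,t_0)\leq2r^3$, and $|\nabla\bar u|^{h-3}\Delta_\infty\bar u\geq-4M$ for upper test functions with non-zero gradient. Rescale the disc to $B_1$, divide by $A$, and add a constant so that $0\leq v\leq1$. The right-hand side becomes $-4K$. We may assume that $\epsilon:=K^{1/(h+2)}$ is small.

By Jensen \cite{Jensen} (see also \cite{Lindqvist}), there is a viscosity solution of
\[ \min\{|\nabla v_\epsilon|-\epsilon,\,-\Delta_\infty v_\epsilon\}=0 \]
with the boundary values of $v$, and $v\leq v_\epsilon\leq v+C\epsilon\leq2$. Put $V:=v_\epsilon+2^{h+1}\epsilon\,(4-v_\epsilon^2)$. Every lower test function for $V$ satisfies $|\nabla\varphi|\geq\epsilon/2$ and
\[ |\nabla\varphi|^{h-3}\Delta_\infty\varphi\leq-(\epsilon/2)^{h-1}\,2^{h+2}\epsilon\cdot\epsilon^2=-8K. \]
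The usual doubling of variables shows that $\bar u-V$ is largest on the boundary. This gives the upper bound for $u-v$. The lower bound follows from the same argument for $-u$.
\end{proof}

\begin{lemma}\label{lem:start}
There is $\alpha=\alpha(h)\in(0,1/3)$ such that $|\nabla u(Z)-\nabla u(Z')|\leq Cd(Z,Z')^\alpha$ in $Q_{2/3}$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:replace} in a disc of radius $R$, with $A=CR$ and $\delta=1/2$. The error is at most $CR^{1+s}$, where $s=1/(2h+4)$. By Corollary~\ref{cor:stat}, in the concentric disc of radius $r$ the function $u(\cdot,t_0)$ is within $C(R^{1+s}+r^{4/3}R^{-1/3})$ of an affine function. With $r=R^{1+3s/4}$ this is $Cr^{1+\alpha}$, where $\alpha=s/(4+3s)$. Campanato's criterion gives the claim.
\end{proof}

The second key result raises the exponent to $1/3$ where the gradient does not vanish.

\begin{proposition}\label{prop:four}
If $\frac12\leq|\nabla u|\leq2$ in $Q_{1/2}$, then $|\nabla u(Z)-\nabla u(Z')|\leq Cd(Z,Z')^{1/3}$ in $Q_{1/4}$.
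\end{proposition}

\begin{proof}
Suppose that $\nabla u$ is $\beta$-H\"older with respect to $d$ in $Q_\varrho$, where $0<\beta<1/3$ and $\varrho\leq1/2$. We show that it is $\beta'$-H\"older in every smaller cylinder $Q_{\varrho'}$, where
\[ \beta':=\min\{1/3,\ \beta+\beta^2/50\}. \]
Starting from Lemma~\ref{lem:start}, finitely many such steps prove the proposition.

Move a given point of $Q_{\varrho'}$ to the origin, and rotate so that $\nabla u(0)$ points along the positive $y$-axis. For small $R$,
\begin{equation}\label{eq:frame}
|u_x|\leq CR^\beta\qquad\text{and}\qquad\tfrac14\leq u_y\leq2\qquad\text{in }Q_{2R}.
\end{equation}
Constants and smallness thresholds may now depend on $\beta$, $\varrho$, $\varrho'$ and the H\"older bound, but not on the chosen point. Every estimate for $u$ also applies to $-u(x,-y,t)$.

\emph{Step 1: Vertical segments.} Let $r$ be small and $|x_0|\leq r$. Let $\ell(y)$ be the affine function equal to $u(x_0,y,0)$ at $y=\pm r$. We claim that
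\begin{equation}\label{eq:vertical}
|u(x_0,y,0)-\ell(y)|\leq Cr^{1+2\beta}\qquad\text{for }|y|\leq r.
\end{equation}
Take $M=Cr^{-1/4}$ in \eqref{eq:time}, and maximize
\[ u(x,y,t)-\ell(y)-r^{-1}(x-x_0)^2-M^2r^{-3}t^2+By^2 \]
over $|x-x_0|\leq r$, $|y|\leq r$, $|t|\leq r^2$. By \eqref{eq:frame} and \eqref{eq:penalty}, the maximum point has $|x-x_0|\leq Cr^{1+\beta}$ and $|t|\leq2r^3$.

If $|y|<r$ there, then Lemma~\ref{lem:sums} with the velocity $(u_x/u_y,1)$ gives $-CM\leq Cr^{2\beta-1}-2B$. This is false when $B$ is a large multiple of $r^{2\beta-1}$. So for such $B$ the maximum lies on $|y|=r$, where the function is at most $Cr^{1+2\beta}$. This proves \eqref{eq:vertical}.

\emph{Step 2: The four-point inequality.} For $Z=(x,y,t)$ and $0\leq b\leq a$ put
\[ G(a,b;Z):=u(x+a,y,t)+u(x-a,y,t)-u(x+b,y,t)-u(x-b,y,t) \]
and $\phi(a,b):=a^{4/3}-b^{4/3}$. Then
\begin{equation}\label{eq:Gint}
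G=\int_b^a\big(u_x(x+s,y,t)-u_x(x-s,y,t)\big)\,ds,\qquad |G|\leq C(a-b)a^\beta.
\end{equation}
Set
\[ \delta:=\beta/20,\quad \gamma:=\beta+\beta\delta/2,\quad r_j:=2^{-j},\quad R_j:=r_j^{3/5},\quad \eta_j:=r_j^{1+\beta+\delta}. \]
We prove by induction, for $j\geq j_0$, that
\begin{equation}\label{eq:Sj}
G\leq\Lambda_j\phi+\eta_j\qquad\text{for }0\leq b\leq a\leq r_j,\ Z\in\overline Q_{R_j},
\end{equation}
where $\Lambda_{j+1}=\Lambda_j+Cr_{j+1}^{\gamma-1/3}$.

Let $j_0$ be large. Note that $\phi\geq(a-b)a^{1/3}$. Treating $a\leq r_{j_0}^{1+\delta}$ and $a>r_{j_0}^{1+\delta}$ separately in \eqref{eq:Gint}, we get \eqref{eq:Sj} for $j=j_0$ with $\Lambda_{j_0}=Cr_{j_0}^{\beta-1/3-\delta/3}$. Since $\gamma>\beta$, the recursion then gives
\begin{equation}\label{eq:Lambda}
\Lambda_j\leq r_j^{\beta-1/3-\delta}\qquad\text{for all }j\geq j_0.
\end{equation}
Now assume \eqref{eq:Sj}. Write $r,R,\eta,\Lambda$ for $r_{j+1},R_{j+1},\eta_{j+1},\Lambda_{j+1}$, and note that $\eta_j\leq4\eta$. The symbol $o(\cdot)$ refers to $r\to0$.

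\emph{Step 3: The edge $a=r$.} We show that
\begin{equation}\label{eq:edge}
G(r,b;Z)\leq\Lambda\phi(r,b)\qquad\text{for }0\leq b\leq r,\ Z\in\overline Q_{R_j}.
\end{equation}
Let $\tau:=r^{1+\delta/2}$. If $r-b\geq\tau$, then $\phi\geq r^{1/3}\tau$, so $\eta_j\leq4r^{\gamma-1/3}\phi$ and \eqref{eq:edge} follows from \eqref{eq:Sj}. If $0<r-b<\tau$, we use that the integrand in \eqref{eq:Gint} is $\beta$-H\"older and that $s^{4/3}$ is convex:
\[ \frac{G(r,b;Z)}{r-b}\leq\frac{G(r,r-\tau;Z)}\tau+C\tau^\beta\leq\Lambda_j\frac{\phi(r,b)}{r-b}+\frac{4\eta}\tau+C\tau^\beta. \]
The last two terms are at most $Cr^\gamma$, and $\phi(r,b)/(r-b)\geq r^{1/3}$. This proves \eqref{eq:edge}, and it fixes the constant in the recursion.

\emph{Step 4: An interior maximum.} Put
\[ \kappa:=\tfrac12\eta r^{-4/3},\qquad\epsilon:=r^{1+3\delta},\qquad\sigma:=\eta r^\delta R^{-2\beta},\qquad M:=C_\delta r^{-\delta}, \]
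and
\[ \Phi(a,b):=\Lambda a^{4/3}-(\Lambda+\kappa)(|b|+\epsilon)^{4/3}. \]
By \eqref{eq:Lambda}, $(\Lambda+\kappa)\epsilon r^{1/3}=o(\eta)$. Hence
\begin{equation}\label{eq:Phi}
\Lambda\phi(a,|b|)-\tfrac12\eta-o(\eta)\leq\Phi(a,b)\leq\Lambda\phi(a,|b|)\qquad\text{for }|b|\leq a\leq r.
\end{equation}
For four points $Z_i=(x_i,y_i,t_i)$ define
\[ a:=\frac{x_1-x_2}2,\quad b:=\frac{x_3-x_4}2,\quad m:=x_1+x_2-x_3-x_4,\quad Z:=\Big(\frac{x_1+x_2}2,y_1,t_1\Big), \]
\[ \Pi:=\frac{m^2}\sigma+\frac1{r^3}\sum_{i=2}^4\Big((y_i-y_1)^2+M^2(t_i-t_1)^2\Big). \]
Let $0\leq\chi\leq1$ be smooth, equal to $0$ in $Q_R$ and to $1$ outside $Q_{3R/2}$, with $|\nabla\chi|\leq C/R$ and $|D^2\chi|+|\chi_t|\leq C/R^2$. Consider
\[ \Theta:=u(Z_1)+u(Z_2)-u(Z_3)-u(Z_4)-\Psi,\qquad\Psi:=\Phi(a,b)+\Pi+10\eta\chi(Z), \]
on the compact set where $Z\in\overline Q_{R_j}$, $|b|\leq a\leq r$, $|m|\leq r$, $|y_i-y_1|\leq r$ and $|t_i-t_1|\leq r^2$. All four points lie in $Q_{2R}$, and their mutual distances $d$ are at most $Cr$.

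We claim that $\Theta\leq\eta$. Taking $\Pi=0$ and $Z\in\overline Q_R$, this gives \eqref{eq:Sj} for $j+1$, by \eqref{eq:Phi}.

Suppose instead that $\max\Theta>\eta$. Move the four points to the line $y=y_1$, $t=t_1$, and then shift $x_3$ and $x_4$ by $m/2$. By \eqref{eq:frame}, \eqref{eq:time} and Young's inequality, this changes the sum of the four values of $\pm u$ by at most
\[ \tfrac12\Pi+C\sigma R^{2\beta}+Cr^3=\tfrac12\Pi+o(\eta). \]
So at the maximum point, by \eqref{eq:Phi},
\[ \tfrac14\eta+\tfrac12\Pi+10\eta\chi(Z)<G(a,|b|;Z)-\Lambda\phi(a,|b|)\leq4\eta. \]
We read off the following.
\begin{itemize}
\item $a<r$ by \eqref{eq:edge}, and $|b|<a$ because $G(a,a;Z)=0$.
\item $a\geq\epsilon$, because $\eta/4<G\leq Ca^{1+\beta}$.
\item $\chi(Z)<1$, so $Z\in Q_{3R/2}\Subset Q_{R_j}$.
\item $\Pi\leq8\eta$, so $m$ and $y_i-y_1$ are $o(r)$, and $t_i-t_1$ is $o(r^2)$.
\end{itemize}
Thus the maximum is interior. Moreover $b\neq0$. Indeed, $u$ is $C^1$ in space and $-\Phi$ has a convex corner at $b=0$, so $\Theta$ cannot be maximal there. Hence $\Psi$ is smooth near the maximum point.

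\emph{Step 5: The second variation.} Let $q_i:=u_x(Z_i)$. The first-order conditions in $x_1,\dots,x_4$ give
\[ q_1-q_2=\Phi_a,\qquad q_3-q_4=-\Phi_b,\qquad q_1+q_2-q_3-q_4=10\eta\chi_x. \]
In Lemma~\ref{lem:sums} choose $\lambda_i$ so that $Z_i$ moves with spatial velocity $(q_i/u_y(Z_i),\,1)$. Then $\lambda_i^2=|\nabla u|^{3-h}u_y^{-2}$, evaluated at $Z_i$. The differences $y_i-y_1$ and $t_i-t_1$ stay constant along this motion.

Put $\vartheta:=1/u_y(Z_1)\in[\frac12,4]$ and $E:=R^\beta r^\beta=r^{8\beta/5}$. By \eqref{eq:frame} and the H\"older continuity of $u_y$, we have $\dot x_i=\vartheta q_i+O(E)$. Since $\eta/R\leq E$,
\[ \dot a=\tfrac12\vartheta\Phi_a+O(E),\qquad\dot b=-\tfrac12\vartheta\Phi_b+O(E),\qquad\dot m=O(E). \]
Both $a$ and $|b|+\epsilon$ are at least $\epsilon$, and $E\epsilon^{-1/3}=o(\kappa)$ because $3\beta/5>2\delta$. Therefore
\[ |\dot a|\leq\tfrac23\vartheta\big(\Lambda+\tfrac13\kappa\big)a^{1/3},\qquad|\dot b|\geq\tfrac23\vartheta\big(\Lambda+\tfrac23\kappa\big)(|b|+\epsilon)^{1/3}. \]
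The powers of $a$ and of $|b|+\epsilon$ now cancel against those in $\Phi_{aa}$ and $\Phi_{bb}$:
\[ \ddot\Phi\leq\tfrac{16}{81}\vartheta^2\Big(\Lambda\big(\Lambda+\tfrac13\kappa\big)^2-(\Lambda+\kappa)\big(\Lambda+\tfrac23\kappa\big)^2\Big)\leq-\tfrac1{50}\kappa^3. \]
It follows that
\[ \ddot\Psi\leq-\tfrac1{50}\kappa^3+CE^2/\sigma+C\eta/R^2. \]

The time derivatives almost cancel. We have $\sum_i\partial_{t_i}\Psi=10\eta\chi_t$. Also $|\partial_{t_i}\Psi|\leq4M$ for $i\geq2$, by \eqref{eq:penalty}, and $|\lambda_i^2-\lambda_1^2|\leq Cr^\beta$. Thus
\[ \sum_i\lambda_i^2\partial_{t_i}\Psi\geq-C\eta/R^2-Cr^\beta M. \]
Lemma~\ref{lem:sums} now yields $\kappa^3\leq C(E^2/\sigma+\eta/R^2+r^\beta M)$, that is,
\[ r^{3\beta-1+3\delta}\leq C\big(r^{17\beta/5-1-2\delta}+r^{\beta+\delta-1/5}+r^{\beta-\delta}\big). \]
Each exponent on the right exceeds the one on the left, because $2\beta/5>5\delta$, $4/5>2\beta+2\delta$ and $1>2\beta+4\delta$. This is a contradiction when $j_0$ is large, and the induction is complete.

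\emph{Step 6: Conclusion.} Since $\beta'\leq1/3$ and $\beta'<\gamma$, the recursion gives $\Lambda_j\leq Cr_j^{\beta'-1/3}$. Take $b=0$ in \eqref{eq:Sj}. We find that the horizontal second differences of $u(\cdot,0)$ in the square $S_r=[-r,r]^2$ are $O(r^{1+\beta'})$ for all small $r$.

On a segment, a function differs from its chord by at most the supremum of its second differences. To see this, take the point of largest deviation and reflect the nearest endpoint in it. Together with \eqref{eq:vertical}, this shows that in $S_r$ the function $u(\cdot,0)$ is within $Cr^{1+\beta'}$ of its bilinear interpolant at the corners. Write the interpolant as $\ell_r(x,y)+e_rxy$ with $\ell_r$ affine.

Comparing $S_r$ with $S_{2r}$ gives $|e_r-e_{2r}|\leq Cr^{\beta'-1}$. Summing from a fixed scale, $|e_r|\leq Cr^{\beta'-1}$. So $|u(\cdot,0)-\ell_r|\leq Cr^{1+\beta'}$ in $S_r$. Campanato's criterion finishes the proof.
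\end{proof}

Part (ii) of the Theorem follows from Lemma~\ref{lem:start}, Proposition~\ref{prop:four} and the scaling \eqref{eq:scaling}. By interpolation in Lemma~\ref{lem:start}, we also get the following.

\begin{corollary}\label{cor:flat}
There is $\epsilon_0=\epsilon_0(h)\in(0,1)$ with this property. If $|u-e\cdot z|\leq\epsilon_0$ in $Q_1$ for a unit vector $e$, then $|\nabla u(0,0)|\leq2$ and
\[ |u(z,0)-u(0,0)-\nabla u(0,0)\cdot z|\leq C|z|^{4/3}\qquad\text{for }|z|<1. \]
\end{corollary}

It remains to prove (i). We use Proposition~\ref{prop:inj} at decreasing scales until the gradient is large enough for Corollary~\ref{cor:flat}. A stopping argument of this kind also appears in \cite{STU}.

Move a given point of $Q_{1/2}$ to the origin, and write $u(z)$ for $u(z,0)$. Put
\[ \Gamma:=8/\epsilon_0,\qquad r_j:=4^{-j}r_0,\qquad g_j:=g_0\,\omega(4^{-j}). \]
Here $g_0\geq1$ is a large constant and $r_0$ is a small one. We choose $r_0$ last, and until then the constants $C$ do not depend on it. Let $v_j$ be $\infty$-harmonic in $B_{r_j}$ with the boundary values of $u$. Define
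\[ k_j:=\begin{cases}r_j^{(3-h)/6}&\text{if }h<3,\\ r_0(1+j)^{-21}&\text{if }h=3,\\ r_0&\text{if }h>3.\end{cases} \]
Let $M_j$ be given by \eqref{eq:time} with $r=r_j$ and $\delta=\max\{0,(3-h)/6\}$. In all three cases
\begin{equation}\label{eq:kj}
M_jr_jg_j^{-h}+r_j^2/g_j\leq Ck_j.
\end{equation}
Put $\epsilon_j:=C_1k_j^{1/(h+2)}$, with $C_1$ large, and consider the statement
\begin{equation}\label{eq:Hj}
\begin{gathered}
|u-v_j|\leq\epsilon_jg_jr_j\ \text{ in }B_{r_j},\\
v_j\text{ is }\mu_j\text{-injective in }B_{r_j/2},\qquad\mu_j=\vartheta_jr_j/g_j^3,\quad1\leq\vartheta_j\leq2.
\end{gathered}
\end{equation}
By \eqref{eq:injholder}, it implies
\begin{equation}\label{eq:oscgrad}
|\nabla v_j-\nabla v_j(0)|\leq2g_j\qquad\text{in }B_{r_j/2}.
\end{equation}
For $g_0$ large, Lemmas~\ref{lem:basic} and~\ref{lem:replace} and Corollary~\ref{cor:stat} give \eqref{eq:Hj} for $j=0$, with $\vartheta_0=2$ and $|\nabla v_0(0)|\leq g_0$.

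\emph{The inductive step.} Suppose that \eqref{eq:Hj} holds and $|\nabla v_j(0)|<\Gamma g_j$. For small $r_0$ we have $\epsilon_j\leq1/2$. In $B_{r_j/2}$ we then have $|\nabla v_j|\leq(\Gamma+2)g_j$, and
\begin{equation}\label{eq:osc}
\osc_{B_{r_j/2}}u\leq Cg_jr_j.
\end{equation}
Lemma~\ref{lem:replace} and \eqref{eq:kj} give the first line of \eqref{eq:Hj} for $j+1$. The constant involved does not depend on $C_1$, so this fixes $C_1$. By comparison, $|v_{j+1}-v_j|\leq\epsilon_jg_jr_j$ in $B_{r_{j+1}}$. Corollary~\ref{cor:stat} then gives
\begin{equation}\label{eq:close}
|\nabla v_{j+1}-\nabla v_j|\leq C\epsilon_j^{1/4}g_j\qquad\text{in }\overline D,\quad D:=B_{2r_{j+1}/3}.
\end{equation}

Let $z\in\partial D$, $|z'|\leq r_{j+1}/2$, $0<s<1$ and $|c|\leq(1-s)\mu_j$. We claim that the maps $F_c$ of $v_j$ satisfy
\begin{equation}\label{eq:margin}
|F_c(z)-F_c(z')|\geq s\,r_j/C.
\end{equation}
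Let $P=\nabla v_j(z)$, $P'=\nabla v_j(z')$ and $T(c):=f_c(P)-f_c(P')$. Note that $|z-z'|\geq r_j/24$. If $|P-P'|\leq g_j/(288(\Gamma+2)^2)$, then $|T(c)|\leq r_j/48$ by \eqref{eq:fc}, and \eqref{eq:margin} follows. Otherwise $z-z'=T(c')$ for some $c'$, and $|c'|\geq\mu_j$ by \eqref{eq:Hj}. Then \eqref{eq:fc} gives
\[ |F_c(z)-F_c(z')|=|T(c'-c)|\geq\tfrac18s\mu_j|P-P'|^3\geq s\,r_j/C, \]
as claimed.

By \eqref{eq:fc} and \eqref{eq:close}, replacing $v_j$ with $v_{j+1}$ changes $F_c$ by at most $C\epsilon_j^{1/4}r_j$ in $\overline D$. Take $s=s_j:=C_2\epsilon_j^{1/4}$ with $C_2$ large. Then $v_{j+1}$ satisfies \eqref{eq:bdry}, and by Proposition~\ref{prop:inj} it is $(1-s_j)\mu_j$-injective in $B_{r_{j+1}/2}$. So we may take
\[ \vartheta_{j+1}:=\min\big\{2,\ 4(g_{j+1}/g_j)^3(1-s_j)\vartheta_j\big\}. \]
We must check that $\vartheta_j$ stays above $1$.
\begin{itemize}
\item If $h\leq3$, then $4(g_{j+1}/g_j)^3\geq1$ and $\sum_js_j\leq1/2$ for small $r_0$. For $h=3$ the sum is at most $Cr_0^{1/20}\sum_j(1+j)^{-21/20}$.
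\item If $h>3$, then $4(g_{j+1}/g_j)^3=4^{1-3/h}>1$, which absorbs the factor $1-s_j$ for small $r_0$.
\end{itemize}
This proves \eqref{eq:Hj} for $j+1$.

\emph{The stopping scale.} If the induction never stops, then \eqref{eq:osc} gives $|u(z)-u(0)|\leq C|z|\omega(|z|)$ for $|z|\leq r_0/2$, and $\nabla u(0)=0$.

Otherwise let $j\geq1$ be the first index with $L:=|\nabla v_j(0)|\geq\Gamma g_j$. By \eqref{eq:close}, also $L\leq Cg_j$. Put $\rho:=r_j/2$ and
\[ \tilde u(z,t):=\frac{u(\rho z,\ \rho^2L^{1-h}t)-u(0,0)}{L\rho}. \]
By \eqref{eq:kj}, the time span $\rho^2L^{1-h}$ is small, so $\tilde u$ solves \eqref{eq:pde} in $Q_1$. Let $e:=\nabla v_j(0)/L$. From \eqref{eq:Hj} and \eqref{eq:oscgrad}, $|\tilde u(z,0)-e\cdot z|\leq4/\Gamma=\epsilon_0/2$. From \eqref{eq:time} and \eqref{eq:kj},
\[ |\tilde u(z,t)-\tilde u(z,0)|\leq M_j\rho L^{-h}+2r_j^2/L\leq Ck_j\leq\epsilon_0/2 \]
for small $r_0$. Now fix $r_0$, and let the constants depend on it.

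Corollary~\ref{cor:flat} applies to $\tilde u$. It gives $|\nabla u(0)|\leq2L\leq C\omega(\rho)$ and, for $|z|<\rho$,
\[ |u(z)-u(0)-\nabla u(0)\cdot z|\leq C\omega(\rho)\rho^{-1/3}|z|^{4/3}\leq C|z|\omega(|z|). \]
The last step uses that $\omega(r)r^{-1/3}$ is non-increasing on $(0,1)$. For $\rho\leq|z|\leq r_0/2$ the same bound follows from \eqref{eq:osc} and $|\nabla u(0)|\leq C\omega(\rho)$.

In both cases $u(\cdot,t)$ has a first-order expansion with remainder $C|z|\omega(|z|)$, uniformly at every point of $Q_{1/2}$. Comparing the expansions at two points gives (i). The Theorem is proved. \qed

\section{Examples}\label{sec:examples}

\subsection{Aronsson's solution}
The function
\[ u=\tfrac34\big(|x|^{4/3}-|y|^{4/3}\big) \]
of \cite{Aronsson} solves \eqref{eq:pde} for every $h$. At the points $(0,y)$ with $y\neq0$ its gradient is non-zero and no better than $1/3$-H\"older. So the exponent in (ii) is optimal for all $h$, and the one in (i) is optimal for $h\leq3$.

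The example is also the source of both comparison objects in the proof. The map $f_1$ is the inverse of its gradient. On the $y$-axis its four-point difference is $G=\frac32(a^{4/3}-b^{4/3})=\frac32\phi$.

\subsection{A solution in one space variable}
For $h>1$ the function
\[ u=\frac h{h+1}|x|^{1+1/h}+\frac th \]
solves \eqref{eq:pde}. This is a direct computation for $x\neq0$. On $x=0$ there are no upper test functions, and the lower ones have $\nabla\varphi=0$ and $\varphi_t=1/h>0$. Since $u_x=|x|^{1/h}\sgn x$, the exponent in (i) is optimal for $h\geq3$. For $h>3$ this also shows that the hypothesis $\nabla u\neq0$ in (ii) is needed.

\appendix
\section{Proof of Lemma \ref{lem:basic}}

\emph{The estimate in space.} This is the method of Ishii and Lions \cite{IL}. We argue twice: first with $\varphi(a)=a^{1/2}$ and target cylinder $Q_{15/16}$, then with $\varphi(a)=a-\frac13a^{3/2}$ and target cylinder $Q_{7/8}$. Let $\psi\geq0$ be smooth, zero in the target cylinder and larger than $\osc u$ outside a slightly bigger one, with $|\nabla\psi|^2\leq C\psi$. Suppose that
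\[ u(z,t)-u(z',t)-L\varphi(|z-z'|)-\psi(z,t) \]
has a positive maximum. For large $L$ it is interior, and $a:=|z-z'|$ is small and positive.

Give $z'$ its own time $s$ and add the penalty $(t-s)^2/\varsigma$. Apply Lemma~\ref{lem:sums} with $\lambda_1=\lambda_2=1$, and let $\varsigma\to0$. The penalty drops out of the sum of the time derivatives. With $e=(z-z')/a$ and $\ell=L\varphi'(a)$, the two gradients are $\ell e+\nabla\psi$ and $-\ell e$. The relative velocity $A_1-A_2$ has a component at least $\ell^{(h-1)/2}$ along $e$, and at most $C\ell^{(h-3)/2}|\nabla\psi|$ across $e$. Dividing by $\ell^{h-1}\geq1$, we obtain
\begin{equation}\label{eq:IL}
L|\varphi''(a)|\leq C+\frac{C\psi}{\ell a}.
\end{equation}
In the first round this says $La^{-3/2}\leq C+CL^{-1}a^{-1/2}$, which is false for large $L$. So $u$ is $1/2$-H\"older in space. In the second round we therefore have $\psi\leq Ca^{1/2}$ at the maximum. Then \eqref{eq:IL} says $La^{-1/2}\leq C+CL^{-1}a^{-1/2}$, which is again false. So $u$ is Lipschitz in space in $Q_{7/8}$, with a constant that we call $L$.

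A $p$-harmonic function is a viscosity solution \cite{JLM} of $v_{\nu\nu}+\frac1{p-1}v_{\nu^\perp\nu^\perp}=0$, where $\nu=\nabla v/|\nabla v|$. Argue as above with $h=1$ and no time variable. The new term is handled by adding $\frac1{p-1}$ times the matrix inequality for the velocities $(\nu_1^\perp,-\nu_2^\perp)$. These differ by at most $C|\nabla\psi|/\ell$, so \eqref{eq:IL} holds with a constant independent of $p$.

\emph{The estimate in time.} The idea, as in the Bernstein arguments of \cite{LLYZ}, is that a large $u_t$ forces a large second derivative along the gradient. If $h>1$, take $\theta=1$ and an integer $N\geq3$ with $(N-1)(h-1)\geq1$. If $h=1$, take any integer $N\geq3$ and $\theta=1-1/N$.

Let $0\leq\zeta\leq1$ be smooth, equal to $1$ in $Q_{3/4}$ and supported in $Q_{13/16}$. For $\tau:=|t-s|>0$ and $\zeta=\zeta(z,t)>0$ put
\[ \sigma:=\frac{M\tau^\theta}{\zeta^2},\qquad w:=\frac{|z-z'|}\sigma,\qquad\Psi:=\sigma(K+w^N). \]
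We show that $u(z,t)-u(z',s)\leq\Psi$ in $Q_{7/8}\times Q_{7/8}$ for suitable constants $K$ and $M\geq1$. The choice $z=z'$ then gives the lemma.

Take $K$ so large that $K+w^N\geq Lw$ for all $w\geq0$. Then $u(z,t)-u(z',s)-\Psi\leq u(z,t)-u(z,s)$. If the supremum of the left side is positive, then along a maximizing sequence $\tau$ is bounded below and $\sigma\leq\osc u/K$. So $\zeta$ is bounded below too, and the supremum is attained.

At the maximum, comparison with $z'=z$ gives $w^{N-1}\leq L$. Hence we can fix $K$, independently of $M$, so that the maximum is interior and $K/2\leq\Psi_\sigma\leq K$. Here $\Psi_\sigma=K-(N-1)w^N$ is the derivative at fixed $z-z'$. The constants below do not depend on $M$.

Put
\[ \eta:=\sigma/\zeta,\qquad m:=\max\{w^{N-1},\eta\},\qquad\xi:=\eta/m\leq1,\qquad\bar m:=\min\{m,1\}. \]
We have $|\nabla_{z'}\Psi|=Nw^{N-1}$ and $|\nabla_z\Psi+\nabla_{z'}\Psi|\leq C\eta$, and both gradients are bounded by $L$. It follows that the vectors of Lemma~\ref{lem:sums} satisfy
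\[ |A_1|+|A_2|\leq C\bar m^{(h-1)/2},\qquad|A_1+A_2|\leq C\xi\,\bar m^{(h-1)/2}. \]
The second bound is the mean value theorem when $w^{N-1}$ exceeds a large multiple of $\eta$. Otherwise $\xi$ is bounded below, and it follows from the first.

Let $b:=\theta\Psi_\sigma\sigma/(t-s)$. Then $\partial_s\Psi=-b$, $\partial_t\Psi=b+O(\eta)$ and $|b|\geq M\tau^{\theta-1}/(C\zeta^2)$. Choose $\lambda_1=1+\xi\sgn b$ and $\lambda_2=-1$. The left side in Lemma~\ref{lem:sums} is then at least $\xi|b|-C\eta$. Along the motion,
\[ |\dot z-\dot z'|\leq C\xi\,\bar m^{(h-1)/2},\qquad|\dot\sigma|\leq C\sigma/\zeta,\qquad|\ddot\sigma|\leq C\sigma/\zeta^2. \]
Since $\Psi=K\sigma+|z-z'|^N\sigma^{1-N}$, the lemma gives
\[ \xi|b|\leq C\sigma^{-1}w^{N-2}\xi^2\,\bar m^{h-1}+C\sigma/\zeta^2. \]
Divide by $\xi$. We have $\sigma/\xi=\max\{\zeta w^{N-1},\sigma\}\leq C$ and $w^{N-2}\xi\leq\eta\,m^{-1/(N-1)}$. Therefore
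\[ M\tau^{\theta-1}\leq Cm^{-1/(N-1)}\,\bar m^{h-1}+C. \]
If $h>1$, the right side is bounded, by the choice of $N$. If $h=1$, then $m\geq\eta\geq\tau^\theta$, so $m^{-1/(N-1)}\leq\tau^{\theta-1}$. In both cases $M\leq C$, and a larger $M$ gives a contradiction. \qed

\begin{thebibliography}{LLYZ}

\bibitem[Aro]{Aronsson} G. Aronsson, \emph{On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$}, Manuscripta Math. 47 (1984).

\bibitem[AIM]{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem[BDM]{BDM} T. Bhattacharya, E. DiBenedetto, J. Manfredi, \emph{Limits as $p\to\infty$ of $\Delta_pu_p=f$ and related extremal problems}, Rend. Sem. Mat. Univ. Politec. Torino (1989).

\bibitem[BI]{BI} B. Bojarski, T. Iwaniec, \emph{$p$-harmonic equation and quasiregular mappings}, Banach Center Publ. 19 (1987).

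\bibitem[Bru]{Brustad} K. K. Brustad, \emph{Infinity-harmonic functions in the plane: Regularity by injectivity}, arXiv:2606.08257.

\bibitem[CIL]{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[CW]{CW} M. G. Crandall, P.-Y. Wang, \emph{Another way to say caloric}, J. Evol. Equ. 3 (2003).

\bibitem[ES]{ES} L. C. Evans, O. Savin, \emph{$C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions}, Calc. Var. Partial Differential Equations 32 (2008).

\bibitem[IJS]{IJS} C. Imbert, T. Jin, L. Silvestre, \emph{H\"older gradient estimates for a class of singular or degenerate parabolic equations}, Adv. Nonlinear Anal. 8 (2019).

\bibitem[IL]{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).

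\bibitem[IM]{IM} T. Iwaniec, J. Manfredi, \emph{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana 5 (1989).

\bibitem[Jen]{Jensen} R. Jensen, \emph{Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient}, Arch. Rational Mech. Anal. 123 (1993).

\bibitem[JS]{JS} T. Jin, L. Silvestre, \emph{H\"older gradient estimates for parabolic homogeneous $p$-Laplacian equations}, J. Math. Pures Appl. 108 (2017).

\bibitem[JK]{JK} P. Juutinen, B. Kawohl, \emph{On the evolution governed by the infinity Laplacian}, Math. Ann. 335 (2006).

\bibitem[JLM]{JLM} P. Juutinen, P. Lindqvist, J. Manfredi, \emph{On the equivalence of viscosity solutions and weak solutions for a quasi-linear equation}, SIAM J. Math. Anal. 33 (2001).

\bibitem[LLYZ]{LLYZ} S.-C. Lee, Y. Lian, H. Yun, K. Zhang, \emph{Time derivative estimates for parabolic $p$-Laplace equations and applications to optimal regularity}, arXiv:2503.04384.

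\bibitem[LY]{LY} S.-C. Lee, H. Yun, \emph{Time derivative estimates for normalized parabolic $p$-Laplace equations}, arXiv:2609.15501.

\bibitem[Lin]{Lindqvist} P. Lindqvist, \emph{Notes on the Infinity Laplace Equation}, Springer, 2016.

\bibitem[Man]{Manfredi} J. Manfredi, \emph{$p$-harmonic functions in the plane}, Proc. Amer. Math. Soc. 103 (1988).

\bibitem[Ope]{OpenAI} OpenAI, \emph{Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions}, preprint, October 2026, github.com/openai/math.

\bibitem[PV]{PV} M. Portilheiro, J. L. V\'azquez, \emph{Degenerate homogeneous parabolic equations associated with the infinity-Laplacian}, Calc. Var. Partial Differential Equations 46 (2013).

\bibitem[Sav]{Savin} O. Savin, \emph{$C^1$ regularity for infinity harmonic functions in two dimensions}, Arch. Ration. Mech. Anal. 176 (2005).

\bibitem[STU]{STU} A. Sobral, E. V. Teixeira, J. M. Urbano, \emph{Qualitative-to-quantitative regularity for degenerate equations}, arXiv:2610.13137.

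\bibitem[Xu]{Xu} K. Xu, \emph{Infinity-harmonic functions and inverse mean curvature flow clusters}, arXiv:2607.06698.

\end{thebibliography}

\end{document}
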